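\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vc}[1]{\mathbf{#1}}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\GL}{GL}
\renewcommand{\thepart}{\Roman{part}}

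\begin{document}

\title[Zero entropy estimates on tori]{Zero entropy estimates for the Katok--Spatzier conjecture on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a totally irreducible abelian group of automorphisms of $\T^n$ that contains a hyperbolic element and has rank at least $14$. We prove that
$$\sup_{\mu}\ \mu\big(\{x\in\T^n: 0<\|x\|\le\delta\}\big)=o(1)$$
as $\delta\to0$, where $\mu$ ranges over all $\Gamma$-invariant probability measures. No entropy assumption is made. It follows that long periodic orbits do not concentrate near finite sets, and that they have a positive proportion of their points in every non-empty open set. For every $\eps>0$, we also find Cartan actions whose non-atomic invariant measures have all non-trivial Fourier coefficients at most $\eps$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

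\part{Introduction}

\section{Introduction}

\subsection{The Katok--Spatzier conjecture on tori}
Let $\Gamma$ be an abelian subgroup of $\GL_n(\Z)$, acting on $\T^n=\R^n/\Z^n$. We call $\Gamma$ \emph{totally irreducible} if it has an element all of whose positive powers have irreducible characteristic polynomial. We call it \emph{hyperbolic} if it has an element with no eigenvalue of modulus $1$. The main examples are the Cartan actions, in which the units of a totally real number field act on the torus attached to its ring of integers. A \emph{periodic measure} is the uniform measure on a finite $\Gamma$-orbit.

A single hyperbolic automorphism has many invariant measures, and each of them is a limit of periodic measures~\cite{sigmund}. In particular, long periodic orbits can spend almost all of their time next to the origin. In higher rank, the opposite behaviour is expected.

\begin{conjecture}\label{conj}
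Let $\Gamma\le\GL_n(\Z)$ be abelian, totally irreducible and hyperbolic, of rank at least $2$. Then Haar measure is the only non-atomic $\Gamma$-invariant probability measure on $\T^n$, and every sequence of distinct periodic measures converges to it.
\end{conjecture}

The first assertion is the toral case of the measure rigidity problem of Katok and Spatzier~\cite{KS}, which goes back to Furstenberg's work on $\times2$ and $\times3$~\cite{furstenberg}. The second is the accompanying equidistribution problem; see~\cite{DH} for its version on the circle.

Berend~\cite{berend} proved the topological counterpart of Conjecture~\ref{conj}: a proper closed invariant set is finite. For ergodic measures of positive entropy, the first assertion is a theorem of Einsiedler and Lindenstrauss~\cite{EL}, following Rudolph~\cite{rudolph} and Katok and Spatzier~\cite{KS}. These results do not show that long periodic orbits, or non-atomic measures of zero entropy, keep any fixed amount of mass away from the origin. To our knowledge, there was no group as in Conjecture~\ref{conj} for which the convergence of such measures to the Dirac mass at $0$ had been excluded.

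We exclude this for every group of sufficiently large rank. The threshold does not depend on the dimension.

\begin{theorem}\label{thm:main}
Let $\Gamma\le\GL_n(\Z)$ be abelian, totally irreducible and hyperbolic, of rank at least $14$. For every $\eps>0$ there is $\delta>0$ such that every $\Gamma$-invariant probability measure $\mu$ on $\T^n$ satisfies
$$\mu\big(\{x:0<\|x\|\le\delta\}\big)\le\eps .$$
\end{theorem}

This covers the Cartan action of every totally real field of degree at least $15$. Theorem~\ref{thm:general} below extends it to reducible groups and to neighbourhoods of invariant subgroups.

\subsection{Relation to equidistribution}
Theorem~\ref{thm:main} gives a form of Conjecture~\ref{conj} with positive proportions in place of asymptotics. All limits of measures are weak-$*$ limits.

\begin{corollary}\label{cor:periodic}
Let $\Gamma$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[label=(\roman*)]
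\item The non-atomic invariant probability measures form a compact set.
\item Every limit of a sequence of distinct ergodic invariant probability measures is non-atomic. In particular, each periodic measure is isolated among the ergodic measures.
\item For every non-empty open set $U\subset\T^n$ there is $c(U)>0$ such that $\mu(U)\ge c(U)$ for all non-atomic invariant probability measures $\mu$, and for all but finitely many periodic measures $\mu$.
\end{enumerate}
\end{corollary}

There is no condition relating the size of a periodic orbit to the order $q$ of its points. The corollary therefore applies to orbits whose size is only a power of $\log q$.

For suitable fields, we obtain Conjecture~\ref{conj} up to an arbitrarily small error.

\begin{theorem}\label{thm:nearhaar}
For every $\eps>0$ there is a totally real number field $F_\eps$, of degree at least $15$, with the following property. Let $F\supset F_\eps$ be a totally real number field, and let $\mu$ be a non-atomic probability measure on $(F\otimes\R)/\OO_F$ that is invariant under $\OO_F^\times$. Then
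$$\Big|\int\chi\,d\mu\Big|\le\eps$$
for every non-trivial character $\chi$ of this torus.
\end{theorem}

By Corollary~\ref{cor:periodic}(ii), the same bound holds for every limit of distinct periodic measures.

\subsection{Overview of the proof and comparison with previous work}
Up to a finite cover, $\Gamma$ is a group of units of a number field $F$, acting on $(F\otimes\R)/\OO_F$. Let $\xi$ be a lift of a point of this torus. Each excursion of its orbit towards the origin comes from an integer $z\in\OO_F$ for which $\xi-z$ has small norm. If this norm is about $e^{-n\ell}$, the excursion occupies a region of diameter $O(\ell)$ in $\Gamma$.

A ball of radius $R\ell$ in a group of rank $r$ has room for about $R^r$ such regions. Our \emph{counting theorem} (Theorem~\ref{thm:count}) says that it contains only $O(R^2)$ of them, for every $\xi$, unless $\ell$ is one of $R^{11+o(1)}$ exceptional dyadic scales. The excursions at a non-exceptional scale then carry mass $O(R^{2-r})$. For $r\ge14$, these masses are summable over all scales.

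The target $\xi$ is arbitrary, so the Subspace Theorem does not apply to it. We apply the theorem to the differences $z-z'$ instead. They may satisfy many linear relations of small height. We therefore pass to a subset over which the relations are evenly spread, and choose a different basis of differences at each embedding. This condition is a form of the semistability used by Faltings and W\"ustholz~\cite{FW}.

The resulting inequality has about $R$ variables, and its coefficients change with $\ell$. Ru and Vojta~\cite{RV} proved a qualitative Subspace Theorem with such moving targets. The quantitative theorem of Evertse and Ferretti~\cite[Theorem 2.3]{EF} has fixed targets, and its number of exceptional ranges of heights is exponential in the dimension. An exponential bound would not give summability in any rank.

We prove a \emph{subspace theorem} (Theorem~\ref{thm:subspace}) with moving targets and polynomially many exceptional scales. It follows Schmidt's method~\cite{schmidt}, with the law of large numbers used as in~\cite{FW,EF} and with Evertse's version of Roth's lemma~\cite{evertse}. Schmidt turns a subspace of codimension $s$ in $\R^\nu$ into a hyperplane of an exterior power, whose dimension can be exponential in $\nu$. We turn it into a determinantal hypersurface in the space of $\nu\times s$ matrices, and filter polynomials by powers of a determinant. Filtrations by powers of polynomials were used in this subject by Corvaja and Zannier~\cite{CZ}.

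The Subspace Theorem has been applied to periods of matrices in~\cite{CRZ}, following~\cite{BCZ}. Those applications concern a single scale, comparable with $\log q$, whereas we must control all scales together. On the circle, Einsiedler and Fish~\cite{EFish} proved measure rigidity without entropy for semigroups of polynomial growth, which are never finitely generated. The closest work to ours is the recent preprint~\cite{circle}. It studies non-concentration for independent multipliers on the circle and Kazhdan sets, for which see also~\cite{BG}. We use no result from it.

Our general result is the following. A \emph{joint eigenvalue} of $\Gamma$ is the homomorphism $\Gamma\to\C^\times$ by which $\Gamma$ acts on a common eigenvector.

\begin{theorem}[Non-concentration estimate]\label{thm:general}
Let $\Gamma\le\GL_n(\Z)$ be abelian and hyperbolic. Suppose that the image of every joint eigenvalue has rank at least $14$. Then, for every closed $\Gamma$-invariant subgroup $Y\le\T^n$,
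$$\lim_{\delta\to0}\ \sup_\mu\ \mu\big(\{x:0<\dist(x,Y)\le\delta\}\big)=0,$$
where $\mu$ ranges over the $\Gamma$-invariant probability measures.
\end{theorem}

A totally irreducible group lies in the centraliser of a matrix with irreducible characteristic polynomial. This centraliser is a field, so every joint eigenvalue is injective. Thus Theorem~\ref{thm:general} contains Theorem~\ref{thm:main}.

We do not prove Conjecture~\ref{conj} for any group, and we obtain nothing in ranks $2$ to $13$. The number $14$ has not been optimised. Our argument bounds the number of exceptional scales but not their size, so the value of $\delta$ in Theorem~\ref{thm:main} is ineffective.

\subsection{Notation}
For $x\in\T^n$, we let $\|x\|$ be its distance to $0$ in the supremum norm. A \emph{scale} is an element of $\{1,2,4,8,\dots\}$. The \emph{house} of an algebraic integer is the largest modulus of its conjugates. The house of a vector or polynomial is the largest house of its coefficients. For a reduced fraction, $\hgt(a/b):=\log\max(|a|,|b|)$. Standard basis vectors are written $\vc e_i$.

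\section{Definitions and reductions}

This section states the counting theorem and the subspace theorem, and deduces Theorem~\ref{thm:general} from the first of them.

\subsection{Clusters and boxes}
Let $F$ be a number field of degree $n$, with ring of integers $\OO$. Put $F_\R:=F\otimes\R$ and $\T_F:=F_\R/\OO$. The letter $\sigma$ ranges over the $n$ embeddings $F\to\C$, extended $\R$-linearly to $F_\R$. For $y\in F_\R$, let
$$\Nm(y):=\prod_\sigma|\sigma y|,$$
and if $\Nm(y)\ne0$, let $\Log y:=(\log|\sigma y|)_\sigma$.

\begin{definition}[Cluster]
A \emph{cluster of range $R$ at scale $\ell$} is a set $\mathcal C\subset\OO$ for which there is $\xi\in F_\R$ such that, for all $z\in\mathcal C$,
$$0<\Nm(\xi-z)\le e^{-n\ell}\qquad\text{and}\qquad\|\Log(\xi-z)\|_\infty\le R\ell .$$
\end{definition}

Next, let $E\subset\R$ be a number field. For an integer $K\ge3$ we always write
$$B:=K^{10}(\log K)^3 .$$

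\begin{definition}[Box]
A \emph{$(K,\tau)$-box at scale $\ell$} is a set
$$\Pi=\{\vc x\in\R^\nu:|L_i(\vc x)|\le A_i\text{ for }1\le i\le\nu\},$$
where $1\le\nu\le K$ and the following hold.
\begin{itemize}
\item The linear forms $L_1,\dots,L_\nu$ are linearly independent, have coefficients in $\OO_E$, and have house at most $e^{\tau\ell}$.
\item The positive numbers $A_i$ satisfy $|\log A_i|\le K\ell$ and $A_1\cdots A_\nu\le e^{-\nu\ell/4}$.
\end{itemize}
The box is \emph{exceptional} if no non-zero $\vc c\in\Z^\nu$ with $\|\vc c\|_\infty\le\exp(e^B\tau\ell)$ is orthogonal to all of $\Pi\cap\Z^\nu$.
\end{definition}

\subsection{Subspace theorem}
In the next statement, the dimension, the forms and the numbers $A_i$ may all change from one scale to another.

\begin{theorem}[Subspace theorem]\label{thm:subspace}
Let $K$ be sufficiently large in terms of $E$, and let $0<\tau\le e^{-B}$. There are at most $B$ scales $\ell\ge1/\tau$ at which an exceptional $(K,\tau)$-box exists.
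\end{theorem}

The proof is given in Part~\ref{part:subspace}.

\subsection{Counting theorem}
In Part~\ref{part:count}, we use Theorem~\ref{thm:subspace} to bound the size of clusters.

\begin{theorem}[Counting theorem]\label{thm:count}
Let $R$ be an integer that is sufficiently large in terms of $F$. For all but at most $R^{11}(\log R)^4$ scales $\ell$, every cluster of range $R$ at scale $\ell$ has at most $4R^2$ elements.
\end{theorem}

\subsection{Deduction of the non-concentration estimate}
For a scale $\ell$, let $S_\ell\subset\T_F$ be the image of
$$\widetilde S_\ell:=\{y\in F_\R:\ |\sigma y|\le1\text{ for all }\sigma,\ \ e^{-2n\ell}<\Nm(y)\le e^{-n\ell}\}.$$
If $y\in\widetilde S_\ell$, every coordinate of $\Log y$ lies in $[-2n\ell,0]$.

\begin{proposition}\label{prop:sum}
Let $\Gamma\le\OO^\times$ have rank at least $14$. Let $\theta(\ell)$ be the supremum of $\mu(S_\ell)$ over all $\Gamma$-invariant probability measures $\mu$ on $\T_F$. Then $\sum_\ell\theta(\ell)<\infty$, where the sum is over all scales.
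\end{proposition}

\begin{proof}
Choose multiplicatively independent $\gamma_1,\dots,\gamma_{14}\in\Gamma$, and write $\gamma^{\vc a}=\prod_i\gamma_i^{a_i}$. On $\OO^\times$, the map $\Log$ has finite kernel and discrete image. After replacing the $\gamma_i$ by a common power, we may therefore assume that
\begin{equation}\label{eq:sep}
\|\Log\gamma^{\vc a}\|_\infty>2n\qquad(\vc a\in\Z^{14}\setminus\{0\}).
\end{equation}
Fix $c>0$ such that, for large $R$, we have $\|\Log\gamma^{\vc a}\|_\infty\le R-2n$ whenever $\vc a\in[0,cR]^{14}\cap\Z^{14}$.

Let $\ell$ be a scale at which the conclusion of Theorem~\ref{thm:count} holds. Let $\mathcal U$ be the set of units $\gamma^{\ell\vc a}$ with $\vc a$ in this cube, so that $|\mathcal U|\ge(cR)^{14}$. Take $x\in\T_F$ and a lift $\xi\in F_\R$.

For each $u\in\mathcal U$ with $ux\in S_\ell$, choose a lift $y_u\in\widetilde S_\ell$ of $ux$, and put $z_u:=\xi-u^{-1}y_u\in\OO$. These integers form a cluster of range $R$ at scale $\ell$. They are also distinct. Indeed, $z_u=z_{u'}$ gives
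$$\|\Log(u/u')\|_\infty=\|\Log y_u-\Log y_{u'}\|_\infty\le2n\ell,$$
and so $u=u'$ by \eqref{eq:sep}. Hence at most $4R^2$ elements $u\in\mathcal U$ satisfy $ux\in S_\ell$. Integrating over $x$ against an invariant measure, we get $\theta(\ell)\le CR^{-12}$, where $C=4c^{-14}$.

Take $R=2^i$. For all large $i$, at most $2^{11i}i^4$ scales have $\theta(\ell)>C2^{-12i}$. The scales with $C2^{-12i}<\theta(\ell)\le C2^{-12(i-1)}$ thus contribute $O(2^{-i}i^4)$ in total. This is summable in $i$, and only finitely many scales with $\theta(\ell)>0$ remain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We use induction on $n$. The hypotheses pass to the groups induced on invariant subtori and on quotient tori. Passing to $\T^n/Y$, we may assume that $Y=\{0\}$.

Suppose that there is an invariant subtorus $T$ with $0<\dim T<n$. A point with $0<\|x\|\le\delta$ either lies in $T$ or satisfies $0<\dist(x,T)\le\delta$. The restriction of $\mu$ to $T$ is invariant and has mass at most $1$. The induction hypothesis for $T$ and for $\T^n/T$ therefore gives the result.

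Otherwise, $\Q^n$ is a faithful simple module over the commutative $\Q$-algebra generated by $\Gamma$. This algebra is then a number field $F$ of degree $n$, and $\Gamma\le\OO^\times$. We may identify $\Q^n$ with $F$ in such a way that $\Z^n\subset\OO$. The covering $\T^n\to\T_F$ is equivariant and injective near $0$, so it suffices to work on $\T_F$.

Fix an embedding $\sigma$. Its kernel in $F_\R$ meets $\OO$ only in $0$, so it maps injectively and equivariantly into $\T_F$. The restriction of $\mu$ to the image lifts to a finite measure on this kernel, invariant under a hyperbolic linear map. Such a map has no recurrent point other than $0$. By Poincar\'e recurrence, the lifted measure is supported at $0$. It follows that the image of $\{y\ne0:\Nm(y)=0\}$ has $\mu$-measure zero.

Let $\delta<1/e$. If $\max_\sigma|\sigma y|\le\delta$ and $\Nm(y)\ne0$, then $y\in\widetilde S_\ell$ for a scale $\ell>\frac12\log(1/\delta)$. The punctured $\delta$-neighbourhood of $0$ therefore has measure at most
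$$\sum_{\ell>\frac12\log(1/\delta)}\theta(\ell),$$
which tends to $0$ by Proposition~\ref{prop:sum}.
\end{proof}

\part{Counting theorem}\label{part:count}

Throughout this part, $R$ is large in terms of $F$, and
$$M:=4R^2+1,\qquad K:=2nR,\qquad\tau_j:=\exp\big(2B(j-2R-1)\big)\quad(0\le j\le2R).$$
We fix a scale $\ell\ge1/\tau_0$ and a cluster of range $R$ at this scale, with $M$ distinct elements $z_1,\dots,z_M$ and target $\xi$. Our aim is to construct an exceptional box.

\section{Construction of a balanced subset}

A \emph{relation} is a vector $\vc c\in\OO^M$ with $\sum_ic_i=0$ and $\sum_ic_iz_i=0$. Let $W_j\subset F^M$ be the $F$-span of the relations of house at most $e^{\tau_j\ell}$. For non-empty $I\subset[M]:=\{1,\dots,M\}$, let $\rk_j(I)$ be the dimension of the image of
$$\spn_F\{\vc e_i-\vc e_{i'}:i,i'\in I\}$$
in $F^M/W_j$. This rank does not increase with $j$. It is at least $1$ when $|I|\ge2$, because the $z_i$ are distinct.

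\begin{lemma}\label{lem:balanced}
There are $0\le j<2R$ and $I\subset[M]$ such that, with $t:=|I|-1$ and $\rho:=\rk_j(I)$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item $1\le\rho\le2R\le t$ and $\rk_{j+1}(I)=\rho$.
\item $\rk_j(I')\ge\rho(|I'|-1)/t$ for every non-empty $I'\subset I$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\rk_1([M])\ge2R$, choose $I$ with $|I|=2R+1$ and $\rk_1(I)=2R$, and take $j=0$. Every non-empty $I'\subset I$ then has $\rk_0(I')=\rk_1(I')=|I'|-1$, which gives both properties.

Otherwise, the $2R$ numbers $\rk_1([M]),\dots,\rk_{2R}([M])$ form a non-increasing sequence in $\{1,\dots,2R-1\}$. Two consecutive terms agree, so $W_j=W_{j+1}$ for some $1\le j<2R$. Among the sets $I$ with $|I|\ge2$, choose one that minimises $\rk_j(I)/(|I|-1)$. This gives (ii). Comparing $I$ with $[M]$, we find that
$$\frac1t\le\frac\rho t\le\frac{2R}{4R^2},$$
so $t\ge2R$. The remaining parts of (i) hold by the choice of $j$.
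\end{proof}

Fix $j,I,t,\rho$ as in the lemma. We now choose a short basis of differences at each embedding.

\begin{lemma}\label{lem:greedy}
For every $\sigma$ there are $i(\sigma,0),\dots,i(\sigma,\rho)\in I$ and $w_{\sigma,1},\dots,w_{\sigma,\rho}\in[-R\ell,R\ell]$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The vectors $\vc e_{i(\sigma,a)}-\vc e_{i(\sigma,0)}$, for $1\le a\le\rho$, are linearly independent modulo $W_j$.
\item $|\sigma(z_{i(\sigma,a)}-z_{i(\sigma,0)})|\le2e^{w_{\sigma,a}}$ for $1\le a\le\rho$.
\item $\sum_\sigma\sum_{a=1}^\rho w_{\sigma,a}\le-n\rho\ell/2$.
\end{enumerate}
The choices are the same for $\sigma$ and for its complex conjugate.
\end{lemma}

\begin{proof}
Fix $\sigma$. List the elements of $I$ as $i_0,\dots,i_t$ so that
$$v_{\sigma,u}:=\log|\sigma(\xi-z_{i_u})|$$
is non-decreasing in $u$. Use the same list for $\overline\sigma$. The function $u\mapsto\rk_j(\{i_0,\dots,i_u\})$ rises from $0$ to $\rho$ in steps of size at most $1$. Let $u_1<\dots<u_\rho$ be the places where it increases, and put
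$$i(\sigma,0):=i_0,\qquad i(\sigma,a):=i_{u_a},\qquad w_{\sigma,a}:=v_{\sigma,u_a}.$$
Then (i) holds by construction, and (ii) is the triangle inequality.

By Lemma~\ref{lem:balanced}(ii), at least $\rho u/t$ of the numbers $u_a$ are at most $u$. Summation by parts gives
$$\frac1\rho\sum_{a=1}^\rho v_{\sigma,u_a}\le\frac1t\sum_{u=1}^tv_{\sigma,u}.$$
Now sum over $\sigma$. We have
$$\sum_\sigma\sum_{u=0}^tv_{\sigma,u}=\sum_{i\in I}\log\Nm(\xi-z_i)\le-(t+1)n\ell,$$
and $v_{\sigma,0}\ge-R\ell$ for each $\sigma$. Since $t\ge2R$, it follows that
$$\frac1\rho\sum_\sigma\sum_aw_{\sigma,a}\le\frac{-(t+1)n\ell+nR\ell}{t}\le-\frac{n\ell}2 .\qedhere$$
\end{proof}

\section{Proof of the counting theorem}

Let $\widetilde F\subset\C$ be the Galois closure of $F$, and put $E:=\widetilde F(\sqrt{-1})\cap\R$.

\begin{lemma}\label{lem:box}
With $\tau:=M^3\tau_j$, there is an exceptional $(K,\tau)$-box at scale $\ell$.
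\end{lemma}

\begin{proof}
Among the vectors $\vc e_i-\vc e_{i'}$ with $i,i'\in I$, choose $\vc f_1,\dots,\vc f_\rho$ that form a basis of their span modulo $W_j$. By Lemma~\ref{lem:balanced}(i), they remain independent modulo $W_{j+1}$. Put
$$x_a:=\vc f_a\cdot(z_1,\dots,z_M),\qquad\vc x:=(x_1,\dots,x_\rho)\in\OO^\rho .$$

Choose a basis of $W_j$ that consists of relations of house at most $e^{\tau_j\ell}$, and adjoin the vectors $\vc f_a$ to it. Let $q\in\OO$ be a non-zero maximal minor of the resulting matrix. By Cramer's rule, each $q(\vc e_i-\vc e_{i'})$ with $i,i'\in I$ is a combination of these vectors with coefficients in $\OO$. These coefficients, and $q$ itself, have house at most
$$M!\,e^{M\tau_j\ell}\le e^{M^2\tau_j\ell},$$
because $\tau_j\ell\ge1$. Take the scalar product with $(z_1,\dots,z_M)$, which annihilates $W_j$. This gives linear forms $\Lambda_{\sigma,a}$ in $\rho$ variables over $\OO$, of house at most $e^{M^2\tau_j\ell}$, such that
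\begin{equation}\label{eq:cramer}
\Lambda_{\sigma,a}(\vc x)=q\,(z_{i(\sigma,a)}-z_{i(\sigma,0)}).
\end{equation}
For each $\sigma$, the forms $\Lambda_{\sigma,1},\dots,\Lambda_{\sigma,\rho}$ are independent, by Lemma~\ref{lem:greedy}(i).

Fix an integral basis $\omega_1,\dots,\omega_n$ of $\OO$. It identifies $\OO^\rho$ with $\Z^\nu$ and $F_\R^\rho$ with $\R^\nu$, where $\nu=n\rho\le K$. We define $\nu$ real linear forms on this space. For a real embedding $\sigma$, take the forms $\vc y\mapsto\sigma(\Lambda_{\sigma,a}(\vc y))$. For a pair $\sigma\ne\overline\sigma$, take twice the real parts and twice the imaginary parts of these expressions. The resulting forms are independent and have coefficients in $\OO_E$. Their house is $O_F(e^{M^2\tau_j\ell})$, which is at most $e^{\tau\ell}$.

Let $\Pi$ be the box in which each form arising from $(\sigma,a)$ is bounded by $\exp(w_{\sigma,a}+\tau\ell)$. The logarithms of these bounds have modulus at most $K\ell$. By Lemma~\ref{lem:greedy}(iii), their sum is at most $-\nu\ell/2+\nu\tau\ell\le-\nu\ell/4$. So $\Pi$ is a $(K,\tau)$-box at scale $\ell$. By \eqref{eq:cramer} and Lemma~\ref{lem:greedy}(ii), it contains $\omega_1\vc x,\dots,\omega_n\vc x$.

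Suppose that $\Pi$ is not exceptional, and let $\vc c\in\Z^\nu$ be a vector that shows this. Let $D_F$ be the discriminant of $F$. Using the basis dual to $(\omega_k)$ under the trace form, we can write
$$D_F\,\vc c\cdot\vc y=\mathrm{Tr}_{F/\Q}\Big(\sum_ab_ay_a\Big)\qquad(\vc y\in\OO^\rho),$$
where the $b_a\in\OO$ are not all zero and have house $O_F(\|\vc c\|_\infty)$. Taking $\vc y=\omega_k\vc x$ for every $k$ gives $\sum_ab_ax_a=0$. Thus $\sum_ab_a\vc f_a$ is a relation. Its house is
$$O_F\big(M\exp(e^BM^3\tau_j\ell)\big),$$
which is at most $\exp(e^{2B}\tau_j\ell)=e^{\tau_{j+1}\ell}$. This relation therefore lies in $W_{j+1}$, contrary to the independence of the $\vc f_a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Suppose that some cluster of range $R$ at scale $\ell\ge1/\tau_0$ has more than $4R^2$ elements. By Lemma~\ref{lem:box}, there is an exceptional $(K,\tau)$-box at scale $\ell$ for one of the $2R$ values $\tau=M^3\tau_j$. Each of these satisfies $\tau\le e^{-B}$ and $\ell\ge1/\tau$. By Theorem~\ref{thm:subspace}, there are at most $2RB$ such scales. There are also $O(RB)$ scales below $1/\tau_0$. The total is $O_F(R^{11}(\log R)^3)$, which is at most $R^{11}(\log R)^4$ for large $R$.
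\end{proof}

\part{Subspace theorem}\label{part:subspace}

In this part, $K$ is large in terms of $E$, and $0<\tau\le e^{-B}$. The exponent in $K^{O(1)}$ is always bounded by an absolute constant. Note that $K^{O(1)}\tau$ is smaller than any fixed negative power of $K$.

In Sections~\ref{sec:prelim} and~\ref{sec:poly}, we fix an exceptional $(K,\tau)$-box $\Pi$ at a scale $\ell\ge1/\tau$. We write $P\lesssim P'$ if $P\le\exp(K^{O(1)}\tau\ell)P'$. Since $\tau\ell\ge1$, this notation absorbs factors such as $2^K$ and $K!$.

\section{Preliminary lemmas}\label{sec:prelim}

\subsection{A gap in the successive minima}
The first lemma combines Minkowski's second theorem with Davenport's lemma (see~\cite{schmidt}). We include a proof of the latter, because we need its dependence on the dimension.

\begin{lemma}\label{lem:gap}
After reordering the pairs $(L_i,A_i)$, there are $1\le\kappa<\nu$, positive numbers $A_1',\dots,A_\nu'$ and linearly independent $\vc g_1,\dots,\vc g_\nu\in\Z^\nu$ such that the following hold.
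\begin{enumerate}[label=(\roman*)]
\item $A_1'\cdots A_\nu'\lesssim1$, and $|\log A_i'|\le3K\ell$ for all $i$.
\item $|L_i(\vc g_j)|\lesssim A_i'$ for all $i,j$, and $|L_i(\vc g_j)|\lesssim e^{-\ell/(5K)}A_i'$ if $j\le\kappa<i$.
\item The space $V:=\spn_\R(\vc g_1,\dots,\vc g_\kappa)$ contains $\Pi\cap\Z^\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The determinant of $L_1,\dots,L_\nu$ is a non-zero element of $\OO_E$ of house $\lesssim1$. Its norm has modulus at least $1$, so $1\lesssim|\det(L_i)|\lesssim1$. By Cramer's rule,
$$\|\vc x\|_\infty\lesssim\max_i|L_i(\vc x)|\lesssim\|\vc x\|_\infty\qquad(\vc x\in\R^\nu).$$
Let $\lambda_1\le\dots\le\lambda_\nu$ be the successive minima of $\Z^\nu$ for the norm $\|\vc x\|_\Pi:=\max_i|L_i(\vc x)|/A_i$. The last display gives $|\log\lambda_j|\le2K\ell$. Minkowski's second theorem states that $2^\nu/\nu!\le\lambda_1\cdots\lambda_\nu\,\mathrm{vol}(\Pi)\le2^\nu$. Hence
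$$1\lesssim\prod_i\lambda_iA_i\lesssim1 .$$
In particular, $\lambda_\nu\ge e^{\ell/5}$.

An exceptional box contains a non-zero integer point, so $\lambda_1\le1$. Starting from the last minimum that is at most $1$, we find $\kappa<\nu$ with
\begin{equation}\label{eq:gap}
\lambda_{\kappa+1}>1\qquad\text{and}\qquad\lambda_{\kappa+1}\ge e^{\ell/(5K)}\lambda_\kappa .
\end{equation}
Choose independent $\vc f_1,\dots,\vc f_\nu\in\Z^\nu$ with $\|\vc f_j\|_\Pi=\lambda_j$. By \eqref{eq:gap}, every integer point of $\Pi$ lies in the span of $\vc f_1,\dots,\vc f_\kappa$.

We next construct $\vc h_j\in\vc f_j+\spn_\R(\vc f_1,\dots,\vc f_{j-1})$, and an ordering of the forms, such that
$$L_i(\vc h_j)=0\quad(i<j),\qquad\|\vc h_j\|_\Pi=|L_j(\vc h_j)|/A_j\le2^j\lambda_j .$$
Suppose that $\vc h_1,\dots,\vc h_{j-1}$ have been found. Start from $\vc y=\vc f_j$. For $i=1,\dots,j-1$ in turn, subtract $(L_i(\vc y)/L_i(\vc h_i))\vc h_i$ from $\vc y$. The subtracted vector has norm $|L_i(\vc y)|/A_i\le\|\vc y\|_\Pi$, so each step at most doubles the norm. Let $\vc h_j$ be the final vector. It is non-zero, and its norm is attained at an index that is at least $j$. We move this index to position $j$.

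Subtracting integer multiples of $\vc f_{j-1},\dots,\vc f_1$ from $\vc f_j$, in this order, we obtain an integer vector
$$\vc g_j=\vc h_j+\sum_{k<j}c_{jk}\vc h_k,\qquad|c_{jk}|\le\tfrac12 .$$
It satisfies
$$|L_i(\vc g_j)|\le A_i\sum_{k\le\min(i,j)}2^k\lambda_k\le2^{\nu+1}A_i\lambda_{\min(i,j)} .$$
The lemma now follows from \eqref{eq:gap}, with $A_i':=\lambda_iA_i$.
\end{proof}

\subsection{A set of degenerate matrices}
Put $s:=\nu-\kappa$. We write $X_1,\dots,X_s$ for the columns of a $\nu\times s$ matrix $X$, and define
$$Z:=\{X\in\R^{\nu\times s}:X_1\in V+\spn_\R(X_2,\dots,X_s)\}.$$
This is the set of values, at real arguments, of the polynomial map $\vc z\mapsto X(\vc z)$ given by
\begin{equation}\label{eq:param}
X_b:=\sum_{j\le\nu}z_{jb}\vc g_j\quad(2\le b\le s),\qquad X_1:=\sum_{j\le\kappa}z_{j1}\vc g_j+\sum_{b=2}^sz_{0b}X_b .
\end{equation}
The map has integer coefficients. The next lemma uses the exceptionality of $\Pi$ to find a line of small height that crosses $Z$ at a point of large height.

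\begin{lemma}\label{lem:line}
There are a matrix $X^\circ\in\{0,1\}^{\nu\times s}$, a matrix $J$ whose only non-zero entry is a $1$ in the first column, and a real-analytic function $\beta$ on a neighbourhood of $0$ in $\R^{\nu\times s}$, such that
$$X^\circ+\beta(U)J+U\in Z$$
for all $U$ in this neighbourhood. Moreover, $\beta(0)\in\Q$ and $\hgt(\beta(0))\ge e^B\tau\ell/K$.
\end{lemma}

\begin{proof}
Choose a set $I$ of $s$ indices such that $(\vc e_j)_{j\in I}$ is a basis of $\R^\nu$ modulo $V$. For $i\notin I$ there are rationals $\beta_{ij}$ with
$$\vc e_i+\sum_{j\in I}\beta_{ij}\vc e_j\in V .$$
These $\kappa$ vectors form a basis of $V$. Fix $j\in I$. Every $\vc x\in V$ then satisfies $x_j=\sum_{i\notin I}\beta_{ij}x_i$. Clearing denominators gives a non-zero integer vector orthogonal to $V$, with entries of modulus at most $\exp(\sum_{i\notin I}\hgt(\beta_{ij}))$. As $\Pi$ is exceptional and $\Pi\cap\Z^\nu\subset V$, some $i\notin I$ has $\hgt(\beta_{ij})\ge e^B\tau\ell/K$.

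Let $X^\circ$ have first column $\vc e_i$, and remaining columns $\vc e_{j'}$ with $j'\in I\setminus\{j\}$. Let $J$ have first column $\vc e_j$. Consider the determinant of the images in $\R^\nu/V$ of the columns of $X^\circ+tJ+U$, in the basis indexed by $I$. It is a polynomial in $(t,U)$ of degree at most $1$ in $t$, and it equals $\pm(t-\beta_{ij})$ at $U=0$. For small $U$ it has a unique root $t=\beta(U)$, which is analytic in $U$. For small $U$, the last $s-1$ columns also remain independent modulo $V$. At the root, the first column is therefore a combination of them modulo $V$.
\end{proof}

\section{Polynomials on the space of matrices}\label{sec:poly}

We construct a basis of polynomials whose typical element is small on the image of the unit polydisc under \eqref{eq:param}. Let
$$\Delta(X):=\det\big(L_{\kappa+a}(X_b)\big)_{1\le a,b\le s}.$$
For $d\ge1$, let $\mathcal A_d$ be the set of $\nu\times s$ matrices $\vc a=(a_{ib})$ of non-negative integers with sum $d$. For $\vc a\in\mathcal A_d$, put $k(\vc a):=\min_ba_{\kappa+b,b}$ and
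$$P_{\vc a}(X):=\bigg(\frac{\Delta(X)}{\prod_bL_{\kappa+b}(X_b)}\bigg)^{k(\vc a)}\prod_{i,b}L_i(X_b)^{a_{ib}} .$$
The denominator cancels, so $P_{\vc a}$ is a homogeneous polynomial of degree $d$. Its \emph{weight} is
$$w(\vc a):=\frac1{d\ell}\sum_{i,b}a_{ib}\log A_i'-\frac{k(\vc a)}{5Kd}.$$

\begin{lemma}\label{lem:basis}
These polynomials have the following properties.
\begin{enumerate}[label=(\roman*)]
\item They are linearly independent, have coefficients in $\OO_E$, and have house at most $\exp(K^{O(1)}\tau d\ell)$.
\item If the entries of $\vc z$ are complex numbers of modulus at most $1$, and $t\in\C$ satisfies $|t|\le e^{-4K\ell}$, then
$$|P_{\vc a}(X(\vc z)+tJ)|\le\exp\big(d\ell\,(w(\vc a)+K^{O(1)}\tau)\big).$$
\item We have $|w(\vc a)|\le4K$. If $d$ is large in terms of $K$, the mean of $w$ on $\mathcal A_d$ is at most $-1/(10K^4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use the coordinates $Y_{ib}=L_i(X_b)$, and grade monomials by their total degree in the variables $Y_{\kappa+b,b}$. Then $P_{\vc a}$ is the sum of $Y^{\vc a}$ and of terms of lower grade. This proves independence. For every conjugate of $P_{\vc a}$, the sum of the moduli of the coefficients is at most $(K^2e^{\tau\ell})^d$, which gives the bound on the house.

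(ii) Let $X=X(\vc z)+tJ$. By Lemma~\ref{lem:gap}(i), the term $tJ$ changes $L_i(X_1)$ by at most $e^{\tau\ell-4K\ell}\le e^{-\ell/(5K)}A_i'$. Lemma~\ref{lem:gap}(ii) then gives $|L_i(X_b)|\lesssim A_i'$ for all $i$ and $b$.

In computing $\Delta(X)$, we may remove $\sum_bz_{0b}X_b$ from the first column. What remains of that column is a combination of $\vc g_1,\dots,\vc g_\kappa$, together with the contribution of $tJ$. The second bound in Lemma~\ref{lem:gap}(ii) therefore gives
$$|\Delta(X)|\lesssim e^{-\ell/(5K)}\prod_{i>\kappa}A_i' .$$
Multiplying these estimates proves (ii).

(iii) The bound for $|w|$ follows from Lemma~\ref{lem:gap}(i). By symmetry, each $a_{ib}$ has mean $d/(\nu s)$. The first term of $w$ thus has mean
$$\frac1{\nu\ell}\log(A_1'\cdots A_\nu')\le K^{O(1)}\tau .$$
As $d\to\infty$, the distribution of $\vc a/d$ tends to the uniform distribution on the standard simplex with $\nu s\ge2$ coordinates. On this simplex, the probability that $s$ given coordinates all exceed $u\in[0,1/s]$ is $(1-su)^{\nu s-1}$. The mean of $k(\vc a)/d$ therefore tends to
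$$\int_0^{1/s}(1-su)^{\nu s-1}\,du=\frac1{\nu s^2}\ge\frac1{K^3}.$$
This proves (iii).
\end{proof}

\section{Proof of the subspace theorem}

We use Siegel's lemma in its usual form. A system of $p$ homogeneous linear equations in $p'>p$ unknowns, with integer coefficients of modulus at most $H\ge1$, has a non-zero integer solution whose entries have modulus at most $(p'H)^{p/(p'-p)}$.

We also use the following result of Evertse. It is the case $\eps=1$ of \cite[Theorem~3]{evertse}, written in affine coordinates over $\Q$. Here $\|G\|_2$ is the Euclidean norm of the vector of coefficients of $G$.

\begin{lemma}[Roth's lemma]\label{lem:roth}
Let $m\ge2$, and let $d_1,\dots,d_m$ be positive integers with $d_h/d_{h+1}\ge2m^3$ for $h<m$. Let $G\in\Z[t_1,\dots,t_m]$ be non-zero, of degree at most $d_h$ in $t_h$. Suppose that $\beta_1,\dots,\beta_m\in\Q$ satisfy
$$d_h\hgt(\beta_h)>(3m^3)^m\big(d_1+\dots+d_m+\log\|G\|_2\big)\qquad(1\le h\le m).$$
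Then $\partial^{\vc k}G(\beta_1,\dots,\beta_m)\ne0$ for some $\vc k$ with $\sum_hk_h/d_h<1$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:subspace}]
Suppose that more than $B$ scales $\ell\ge1/\tau$ carry an exceptional box. Put $m:=\lceil K^{10}\log K\rceil$. Since $B\ge m\lceil\log_2(2m^3)\rceil$, we can choose such scales $\ell_1<\dots<\ell_m$ with $\ell_{h+1}/\ell_h\ge2m^3$. Fix an exceptional box at each of them, and mark the objects attached to the $h$-th box with the index $h$.

Let $D$ be a power of two, so large that Lemma~\ref{lem:basis}(iii) applies to all the integers $d_h:=D/\ell_h$. Note that $d_h\le\tau D$.

\medskip\noindent\textbf{Step 1: the auxiliary polynomial.}
For a tuple $\vc a=(\vc a_1,\dots,\vc a_m)$ with $\vc a_h\in\mathcal A_{h,d_h}$, put
$$P_{\vc a}:=\prod_{h=1}^mP_{h,\vc a_h}(X^{(h)}),$$
where $X^{(1)},\dots,X^{(m)}$ are separate matrices of variables. These products are linearly independent. Their number $\mathcal N$ equals the number of monomials of degree $d_h$ in $X^{(h)}$ for every $h$, and
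$$\mathcal N\le\prod_hK^{2d_h}\le\exp(K^{O(1)}\tau D).$$

Call $\vc a$ \emph{good} if $\sum_hw_h(\vc a_h)\le-m/(20K^4)$. Let $d_E:=[E:\Q]$. By Lemma~\ref{lem:basis}(iii) and Chebyshev's inequality, the proportion of tuples that are not good is at most
$$\frac{16K^2m}{(m/(20K^4))^2}=\frac{6400K^{10}}m\le\frac1{2d_E}.$$

We look for coefficients $c_{\vc a}\in\OO_E$, not all zero, such that
$$Q:=\sum_{\vc a\text{ good}}c_{\vc a}P_{\vc a}$$
has rational integer coefficients. Expand in an integral basis of $\OO_E$ that contains $1$. The requirement becomes a system of $(d_E-1)\mathcal N$ linear equations in at least $(d_E-\frac12)\mathcal N$ integer unknowns. By Lemma~\ref{lem:basis}(i), its coefficients are integers of modulus at most $\exp(K^{O(1)}\tau D)$. The exponent in Siegel's lemma is at most $2d_E$. We obtain $Q\ne0$ such that the numbers $c_{\vc a}$ and the coefficients of $Q$ all have modulus at most $\exp(K^{O(1)}\tau D)$.

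\medskip\noindent\textbf{Step 2: vanishing on $Z_1\times\dots\times Z_m$.}
The polynomial
$$\Phi(\vc z,\vc t):=Q\big(X^{(1)}(\vc z_1)+t_1J_1,\dots,X^{(m)}(\vc z_m)+t_mJ_m\big)$$
has integer coefficients. Consider the complex polydisc on which all entries of $\vc z$ have modulus at most $1$ and $|t_h|\le e^{-4K\ell_h}$. By Lemma~\ref{lem:basis}(ii), on this polydisc
$$|\Phi|\le\exp\Big(D\Big(-\frac m{20K^4}+K^{O(1)}\tau\Big)\Big).$$

Let $\vc k$ satisfy
\begin{equation}\label{eq:index}
\sum_hk_h/d_h\le1,
\end{equation}
which is the same as $\sum_hk_h\ell_h\le D$. By Cauchy's inequality, each monomial of $\Phi$ whose exponent in $\vc t$ is $\vc k$ has a coefficient of modulus at most
$$\exp\Big(D\Big(-\frac m{20K^4}+K^{O(1)}\tau+4K\Big)\Big)<1 .$$
All these coefficients are therefore zero. Since \eqref{eq:param} parametrises $Z_h$, we conclude that
\begin{equation}\label{eq:vanish}
\partial_{\vc t}^{\vc k}\,Q\big(X^{(1)}+t_1J_1,\dots,X^{(m)}+t_mJ_m\big)\Big|_{\vc t=0}=0
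\end{equation}
whenever $X^{(h)}\in Z_h$ for every $h$ and \eqref{eq:index} holds.

\medskip\noindent\textbf{Step 3: reduction to Roth's lemma.}
Let $\vc U=(U_1,\dots,U_m)$ be a tuple of matrices of variables, and expand
$$Q\big(X_1^\circ+t_1J_1+U_1,\dots,X_m^\circ+t_mJ_m+U_m\big)=\sum_{\vc b}G_{\vc b}(\vc t)\,\vc U^{\vc b}.$$
This polynomial is non-zero. Choose $\vc b_0$ of least total degree such that $G:=G_{\vc b_0}\ne0$. Then $G$ has integer coefficients and degree at most $d_h$ in $t_h$. Each variable of $Q$ was replaced by a sum of at most three terms with coefficient $1$, so
$$\log\|G\|_2\le K^{O(1)}\tau D .$$

Let $\vc k$ satisfy \eqref{eq:index}. By Lemma~\ref{lem:line} and \eqref{eq:vanish}, for all $\vc U$ near $0$ we have
$$\sum_{\vc b}(\partial^{\vc k}G_{\vc b})\big(\beta_1(U_1),\dots,\beta_m(U_m)\big)\,\vc U^{\vc b}=0 .$$
By the choice of $\vc b_0$, the coefficient of $\vc U^{\vc b_0}$ in the Taylor series of the left-hand side is $\partial^{\vc k}G(\beta_1(0),\dots,\beta_m(0))$. This derivative therefore vanishes for every $\vc k$ satisfying \eqref{eq:index}.

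On the other hand, $d_h/d_{h+1}\ge2m^3$, and Lemma~\ref{lem:line} gives $d_h\hgt(\beta_h(0))\ge e^B\tau D/K$. We also have
$$(3m^3)^m\big(d_1+\dots+d_m+\log\|G\|_2\big)\le\exp\big(O(K^{10}(\log K)^2)\big)\,\tau D .$$
Since $B=K^{10}(\log K)^3$, the hypotheses of Lemma~\ref{lem:roth} hold for large $K$. Its conclusion contradicts the vanishing just proved.
\end{proof}

\part{Appendices}
\appendix

\section{Limits of invariant measures}

We use Berend's theorem~\cite{berend} in the following form. If $\Gamma\le\GL_n(\Z)$ is abelian, totally irreducible and hyperbolic, of rank at least $2$, then $\T^n$ is the only infinite closed $\Gamma$-invariant subset of $\T^n$.

\begin{proof}[Proof of Corollary~\ref{cor:periodic}]
An atom of an invariant probability measure has a finite orbit. It is thus fixed by a power of a hyperbolic element, and so it is a torsion point.

Let $\mu_j\to\mu$ be invariant probability measures, and let $Y$ be the group of $q$-torsion points. Suppose that $\mu_j(Y)=0$ for all large $j$. Then, for every $\delta>0$,
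$$\mu(Y)\le\liminf_{j\to\infty}\mu_j\big(\{x:\dist(x,Y)<\delta\}\big)\le\sup_j\mu_j\big(\{x:0<\dist(x,Y)\le\delta\}\big).$$
Theorem~\ref{thm:general} gives $\mu(Y)=0$.

The assumption on $\mu_j(Y)$ holds for every $q$ if the $\mu_j$ are non-atomic. It also holds if they are distinct and ergodic, since only finitely many ergodic measures charge the finite invariant set $Y$. This proves (i) and (ii).

If (iii) fails, there is a sequence of non-atomic invariant measures, or of distinct periodic measures, with $\mu_j(U)\to0$. Any limit point $\mu$ is non-atomic and satisfies $\mu(U)=0$. Its support is an infinite proper closed invariant set, which contradicts Berend's theorem.
\end{proof}

\section{Actions whose invariant measures are nearly Haar}

If $F\ne\Q$ is totally real, Dirichlet's unit theorem provides a unit whose conjugates have distinct moduli, none equal to $1$. The action of $\OO_F^\times$ on $\T_F$ is therefore totally irreducible and hyperbolic, of rank $[F:\Q]-1$. The same holds for its action on the character group of $\OO_F$, which is given by the transposed matrices.

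The next lemma is standard.

\begin{lemma}\label{lem:subtori}
A non-atomic probability measure that is invariant under a totally irreducible group gives mass zero to every proper closed subgroup of the torus.
\end{lemma}

\begin{proof}
Otherwise, some coset of a proper subtorus has positive mass. Choose such a coset of least dimension. Its images under the group have equal mass, and two distinct images meet in a null set. There are thus finitely many images, so a subgroup of finite index preserves the subtorus. By total irreducibility the subtorus is trivial, and the coset is an atom.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nearhaar}]
Fix a totally real field $F_0$ of degree $15$, with ring of integers $\OO_0$ and integral basis $\omega_1,\dots,\omega_{15}$. This basis identifies the character group of $\OO_0$ with $\T^{15}$. By Theorem~\ref{thm:main}, there is $\delta>0$ such that every $\OO_0^\times$-invariant probability measure on this group gives mass at most $\eps/2$ to $\{\psi:0<\|\psi\|\le\delta\}$.

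Take an integer $H\ge1/(\eps\delta)$, and let $\mathcal B$ be the set of sums $\sum_ka_k\omega_k$ with integers $1\le a_k\le H$. Summing a geometric series gives
\begin{equation}\label{eq:geom}
\bigg|\frac1{|\mathcal B|}\sum_{a\in\mathcal B}\psi(a)\bigg|\le\frac1{2H\delta}\le\frac\eps2\qquad\text{if }\|\psi\|>\delta .
\end{equation}

For a large positive integer $b$, consider the polynomial
$$f(T):=(T-b)\prod_{a\in\mathcal B}(T-a)-1\in\OO_0[T].$$
For each embedding $\sigma$ of $F_0$, the polynomial $b^{-1}\sigma f$ tends to $-\prod_a(T-\sigma a)$ as $b\to\infty$. The limit has $|\mathcal B|$ simple real roots. For large $b$, the polynomial $\sigma f$ therefore has at least $|\mathcal B|$ real roots, and so all of its $|\mathcal B|+1$ roots are real. Let $\eta$ be a root of $f$, and put $F_\eps:=F_0(\eta)$. This field is totally real, and $a-\eta$ is a unit for every $a\in\mathcal B$.

Now let $F$, $\mu$ and $\chi$ be as in the statement. Averaging over these units, we obtain
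$$\Big|\int\chi\,d\mu\Big|=\bigg|\frac1{|\mathcal B|}\sum_{a\in\mathcal B}\int\chi\big((a-\eta)x\big)\,d\mu(x)\bigg|\le\int\bigg|\frac1{|\mathcal B|}\sum_{a\in\mathcal B}\chi(ax)\bigg|\,d\mu(x).$$
For $x\in\T_F$, let $\psi_x$ be the character $a\mapsto\chi(ax)$ of $\OO_0$. The map $x\mapsto\psi_x$ commutes with $\OO_0^\times$, so it carries $\mu$ to an invariant measure. If $\psi_x$ is trivial then $x\in\ker\chi$, and this set is null by Lemma~\ref{lem:subtori}. The points with $\|\psi_x\|\le\delta$ thus contribute at most $\eps/2$ to the last integral. By \eqref{eq:geom}, the remaining points also contribute at most $\eps/2$.
\end{proof}

\end{document}
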